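# Gomory–Hu trees from lists and minimum-cost flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof that a Gomory–Hu tree of a weighted graph can be computed in $\tilde O(m+n^{1.5})$ time. This contains both bounds in Zhang's *Gomory-Hu Trees in Quadratic Time*. Besides the flow algorithm used in that paper, we cite only two classical theorems, from 1961 and 1976.

## 1. Introduction

Let $G=(V,E,w)$ be an undirected graph with $n$ vertices, $m$ edges and positive integer weights of total $W$. A *Gomory–Hu tree* is a weighted tree on $V$ with the following property. For all $u\ne v$, deleting a lightest edge of the $u$–$v$ path gives a minimum $(u,v)$-cut of $G$, whose value is the weight of that edge.

The notation $\tilde O$ hides powers of $\log(nW)$. Zhang's bound has the same kind of dependence on $W$, through its flow subroutine.

### Previous results

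Gomory and Hu [1] used $n-1$ maximum flows. Zhang [2] and, independently, Abboud, Krauthgamer, Li, Panigrahi, Saranurak and Trabelsi [3] obtained time $\tilde O(n^2)$, and $(m+n^{1.5})^{1+o(1)}$ for unweighted graphs.

Time $m^{1+o(1)}$ was later achieved for weighted graphs, first with randomization [4] and then deterministically [5]. These algorithms use heavier machinery, and their bounds do not imply $\tilde O(n^2)$. The preprint [6] announced a simple reduction to maximum flows, of total size $\tilde O(m)$ for unweighted graphs and $\tilde O(n^2)$ for weighted graphs.

### What is new

**Theorem.** *A Gomory–Hu tree can be computed, with high probability, by minimum-cost flow computations on networks with $\tilde O(n)$ vertices and $\tilde O(m+n)$ arcs in total, plus $\tilde O(m+n)$ further time. Hence it can be computed in $\tilde O(m+n^{1.5})$ time.*

Since $m\le n^2$ once parallel edges are merged, this gives both parts of the main theorem of [2]. We keep the three-step plan of [2, 3] and simplify each step.

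| Step | In [2, 3] | Here |
|---|---|---|
| Find cuts, given a guide | Centroids, random pruning, isolating cuts and, in [2], two mutually recursive procedures | One deterministic recursion that halves a list (§3) |
| Find a guide | Steiner packing, using sparsification and approximate Steiner trees, or dynamic shortest paths in the unweighted case | Polylogarithmically many flows, for all weights (§4) |
| Build the tree | A separate reduction to verifying cut values | The classical procedure, applied to the cuts already found (§5) |

The proof needs no isolating cuts lemma, cut-threshold algorithm, sparsifier, expander decomposition or dynamic graph algorithm. In exchange, it uses minimum-cost flows rather than only maximum flows, and the exponent of the logarithm is a large constant.

The literature is cited from memory. I recall the statement of [6] but not its proof in checkable detail, so I cannot compare with it line by line or rule out later work.

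**Borrowed ideas.** Guides and the use of splitting-off come from [3], following Karger's minimum-cut algorithm. The largest-estimate rule in §3 is from [2]. Section 4 combines Borůvka-style merging, the bit colourings of Li and Panigrahi, and multiplicative weights in the style of Plotkin, Shmoys and Tardos. The random root in §5 is due to Abboud, Krauthgamer and Trabelsi. The accounting of contracted edges follows Li and Panigrahi.

## 2. Preliminaries

Let $\partial X$ be the set of edges leaving $X\subseteq V$, let $\delta(X)$ be its weight, and let $\bar X=V\setminus X$. An *$(A,A')$-cut* is a set $X$ that contains $A$ and avoids $A'$. The minimum value of a $(u,v)$-cut is $\lambda(u,v)$. Checking each edge gives

$$\delta(X\cap Z)+\delta(X\cup Z)\le\delta(X)+\delta(Z),\tag{1}$$

$$\delta(X\setminus Z)+\delta(Z\setminus X)\le\delta(X)+\delta(Z).\tag{2}$$

The graph $G/Z$ is obtained by contracting $Z$, deleting loops and merging parallel edges. We identify its cuts with the cuts of $G$ that do not split $Z$.

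**Size bound.** For disjoint sets $Z_1,\dots,Z_p$, the graphs $G/\bar Z_1,\dots,G/\bar Z_p$ and $G/Z_1/\cdots/Z_p$ have at most $n+2p$ vertices and $m+n$ edges in total. Indeed, $G/\bar Z_i$ has the edges inside $Z_i$ and at most $|Z_i|$ others, and the last graph has no edge from inside any $Z_i$. All these graphs can be built in $\tilde O(m+n)$ time.

We cite three results.

**(A) Flows [7].** In a directed network with $n$ vertices, $m$ arcs, and integer capacities and costs bounded by $C$, an integral minimum-cost maximum flow can be found with high probability in $(m+n^{1.5})\operatorname{polylog}(nC)$ time.

One such computation finds a minimum $(A,A')$-cut, or a cheapest flow of a prescribed value if one exists.

**(B) Splitting-off [8].** Let $x$ be a vertex of a multigraph in which all degrees are even. The edges at $x$ can be paired, and each pair $ax,xb$ replaced by an edge $ab$, without changing $\lambda(u,v)$ for any $u,v\neq x$.

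**(C) The Gomory–Hu procedure [1].** Maintain a tree whose nodes, called *bags*, partition $V$. Start with one bag. For a bag $U$, form $G_U$ from $G$ by contracting the vertices in each component of the tree minus $U$.

A step chooses distinct $v,r\in U$ and a minimum $(v,r)$-cut $X$ of $G_U$. It replaces $U$ by $U\cap X$ and $U\setminus X$, joined by an edge of weight $\delta(X)$. Each former neighbour is attached to the side containing its contracted vertex. Any sequence of steps that ends in singleton bags produces a Gomory–Hu tree.

**Conventions.** Call a computation on a graph with $n$ vertices and $m$ edges *cheap* if it uses flow networks with $\tilde O(n)$ vertices and $\tilde O(m+n)$ arcs in total, plus $\tilde O(m+n)$ further time. All capacities and costs will be $(nW)^{O(1)}$.

Hidden logarithms and "with high probability" always refer to the original input. We treat (A) as error-free, since we can repeat it $O(\log n)$ times and keep the best feasible answer. If an unlikely failure makes a later step impossible or too slow, the algorithm aborts.

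## 3. Cuts that alternate rarely along a list

Fix a root $r$. Each vertex $v\neq r$ remembers the best $(v,r)$-cut offered to it so far. Its value is $\mu(v)$, initially $\infty$.

Let $B$ be a nonempty list of distinct vertices other than $r$. Write $\operatorname{alt}_B(X)$ for the number of consecutive pairs of $B$ with exactly one member in $X$.

> **Search$(G,B,k)$**
>
> 1. If $k=0$ or $|B|=1$, offer a minimum $(B,r)$-cut to every vertex of $B$ and return.
> 2. Split $B$ in the middle. Call Search on each half, with graph $G$ and parameter $k-1$.
> 3. Name the halves $B_1,B_2$ so that $B_1$ contains a vertex of $B$ with the largest current $\mu$. Compute a minimum $(B_2,\,B_1\cup\{r\})$-cut $Z$.
> 4. Call Search$(G/Z,B_1,k)$ and Search$(G/\bar Z,B_2,k)$. In the second call, the contracted vertex is the root.

**Lemma 1.** *Suppose $r\notin X$ and $\operatorname{alt}_B(X)\le k$. After Search$(G,B,k)$, every $v\in X\cap B$ has $\mu(v)\le\delta(X)$. For constant $k$, Search is cheap.*

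*Proof.* We use induction on $|B|$. If step 1 applies, then $B\subseteq X$ and the claim is clear. If $X$ has fewer than $k$ alternations in the half containing $v$, step 2 suffices. Otherwise the other half has no alternation, so it lies inside $X$ or avoids $X$.

Suppose $v\in B_2$ and $B_1\subseteq X$. After step 2, every vertex of $B_1$ has $\mu\le\delta(X)$ by induction. By the choice of $B_1$, so does $v$.

In the three remaining cases, define $Z'$ and $X'$ as follows.

| Case | $Z'$ | $X'$ |
|---|---|---|
| $v\in B_2$ and $B_1\cap X=\emptyset$ | $X\cup Z$ | $X\cap Z$ |
| $v\in B_1$ and $B_2\subseteq X$ | $X\cap Z$ | $X\cup Z$ |
| $v\in B_1$ and $B_2\cap X=\emptyset$ | $Z\setminus X$ | $X\setminus Z$ |

In each case $Z'$ is a $(B_2,B_1\cup\{r\})$-cut, so $\delta(Z')\ge\delta(Z)$. Then (1) or (2) gives $\delta(X')\le\delta(X)$. The set $X'$ avoids $r$, agrees with $X$ on the half containing $v$, and is a cut of the graph passed to that half in step 4. Induction gives $\mu(v)\le\delta(X')\le\delta(X)$.

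For the cost, consider the calls reached through step 4 alone. They form a binary tree of depth $O(\log n)$ with fewer than $n$ internal nodes. By the size bound, level $j$ has at most $3n$ vertices and $m+3nj$ edges in total. Each of these calls computes one flow and makes at most two calls with parameter $k-1$ on its own graph. So raising $k$ by one multiplies the total size by a polylogarithmic factor. ∎

**Storing cuts.** An offered cut is stored once, as a list of vertices of the contracted graph in which it was found. Each contracted vertex points to the vertices merged into it. Contractions nest to depth $O(\log n)$, so a stored cut $X$ can be written out in $\tilde O(|X|)$ time. For a set $U$ fixed in advance, we also record $|X\cap U|$, by keeping a count in each contracted vertex.

## 4. Finding a good list

In this section all weights are even, $\tau$ is a positive multiple of $4$, and $S\subseteq V$ satisfies $\lambda(u,v)\ge\tau$ for all distinct $u,v\in S$. We will order $S$ so that any given cut of value $O(\tau)$ has $O(1)$ expected alternations.

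The order comes from a forest on $S$, whose edges need not belong to $G$. Let $\operatorname{cr}_F(X)$ count the edges of a forest $F$ with exactly one end in $X$. Put $R=8\lceil\log_2 n\rceil^2$.

**Lemma 2.** *Given positive integer edge lengths $y_e\le(nW)^{O(1)}$, a cheap randomized procedure finds a forest $F$ on $S$ with at most $19$ trees, and loads $x_e\ge0$, such that:*

- *(a) always, $x_e\le Rw_e$ for every edge $e$;*
- *(b) always, $\sum_e y_ex_e\le4\sum_e y_ew_e$;*
- *(c) for every $X\subseteq V$, $\ \mathbb E[\operatorname{cr}_F(X)]\le\frac1\tau\,\mathbb E\big[\sum_{e\in\partial X}x_e\big]$.*

*Proof.* Start with the edgeless forest and $x=0$. While $F$ has $N\ge20$ trees, put $b=\lceil\log_2N\rceil$ and $q=\lfloor N/(4b)\rfloor\ge1$, and perform the following round.

> 1. Give the trees distinct $b$-bit labels. Each bit position and bit value defines a colouring: trees with that value in that position are red, and the others are blue.
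> 2. For each of these $2b$ colourings, seek a cheapest integral flow of value $q\tau$ from red vertices to blue vertices, with capacities $w$ and costs $y$, in which each red tree supplies at most $\tau$ units. Keep the cheapest flow found, and add its amount on each edge $e$ to $x_e$.
> 3. Decompose this flow into $q\tau$ unit paths. Number them so that paths starting in the same tree are consecutive. Choose a uniformly random residue modulo $\tau$. For each path whose number has that residue, add to $F$ an edge joining its ends.

In step 2, each supply limit is enforced by one extra node, fed from the source by an arc of capacity $\tau$. We show below that some colouring admits the required flow. Since lengths are positive, a cheapest flow is acyclic. In particular, it uses each edge in only one direction.

*Proof of (a).* Step 3 selects exactly $q$ paths. They start in distinct red trees and end in blue trees. So $F$ remains a forest, and $N$ drops by $q\ge N/(8b)$. Hence there are at most $R$ rounds, and each adds at most $w_e$ to $x_e$.

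*Proof of (c).* A path whose ends are separated by $X$ uses an edge of $\partial X$. The number of such paths in a round is therefore at most that round's flow on $\partial X$. Given the past, each is selected with probability $1/\tau$. Now sum over the rounds.

*Existence of the flow, and proof of (b).* For the analysis only, replace each edge $e$ by $w_e$ parallel copies, and apply (B) to each vertex outside $S$ in turn, discarding loops. Each remaining edge represents a walk in $G$, which we shorten to a path. We obtain paths $P_1,P_2,\dots$ with ends in $S$ such that:

- together they use each edge $e$ at most $w_e$ times;
- for every nonempty $A\subsetneq S$, at least $\tau$ of them have exactly one end in $A$.

Sort them by $y$-length, $L_1\ge L_2\ge\cdots$, and pad this sequence with zeros. Then $\sum_iL_i\le\sum_e y_ew_e$. Put $h=\tau/4$.

Consider a round with $N$ trees. Let each tree pick $\tau$ paths having exactly one end in it, directed away from it. A path is picked at most once in each direction. Discard all picks of $P_1,\dots,P_{Nh}$. At least $N\tau-2Nh=N\tau/2$ picks remain, each of length at most $L_{Nh}$.

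Each pick runs from red to blue in at least one colouring. So in some colouring, at least $N\tau/(4b)\ge q\tau$ of the remaining picks run from red to blue. These are distinct paths, because a path cannot run from red to blue in both directions. Any $q\tau$ of them form a flow allowed in step 2. The cost of the round is therefore at most

$$q\tau L_{Nh}\le\tau\sum_{j=N-q+1}^{N}L_{jh}.$$

Different rounds have disjoint ranges of $j$. Since the $L_i$ are nonincreasing,

$$\sum_e y_ex_e\le\tau\sum_{j\ge1}L_{jh}\le\frac{\tau}{h}\sum_iL_i\le4\sum_e y_ew_e .$$

*Cost.* There are $O(R\log n)$ flow computations, each with $O(n)$ vertices and $O(m+n)$ arcs.

Step 3 needs only the ends of the paths. Scan the flow in topological order, representing the units on an arc as a sequence of runs (starting vertex, multiplicity) in a balanced search tree. At each vertex, concatenate the incoming sequences and split the result among the outgoing arcs. Each split creates at most one new run. In $\tilde O(m+n)$ time we thus obtain $O(m+n)$ triples (start, end, multiplicity), which suffice to number and select the paths. ∎

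By (b), the loads are small on a weighted average over the edges. Reweighting makes them small on every edge.

**Lemma 3.** *A cheap randomized procedure finds an ordering $B$ of $S$ such that, for every $X\subseteq V$,*

$$\mathbb E[\operatorname{alt}_B(X)]\le 26\,\delta(X)/\tau+18 .$$

*Proof.* Call Lemma 2 a total of $K=R\lceil\log_2W\rceil$ times. Let $z_e$ be the sum of the loads placed on $e$ so far, divided by $Rw_e$. Each call uses the lengths $y_e=2^{\lfloor z_e\rfloor}$.

The potential $\Phi=\sum_e w_e2^{z_e}$ starts at $W$. By (a), one call raises $z_e$ by $x_e/(Rw_e)\le1$. Using $2^t\le1+t$ on $[0,1]$, and then (b), the call raises $\Phi$ by at most

$$\frac1R\sum_e2^{z_e}x_e\le\frac2R\sum_e y_ex_e\le\frac8R\sum_e y_ew_e\le\frac8R\,\Phi .$$

So throughout the process,

$$2^{z_e}\le\Phi\le W\exp(8K/R)\le2^{13K/R}.$$

In particular, all lengths are at most $(2W)^{13}$, and the total load on $e$ is at most $13Kw_e$.

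Choose one of the $K$ forests uniformly at random and call it $F$. Applying (c) to each call, conditioned on the earlier calls, gives $\mathbb E[\operatorname{cr}_F(X)]\le13\,\delta(X)/\tau$.

List each tree of $F$ in depth-first preorder, and concatenate the lists to form $B$. A preorder is a subsequence of a walk that traverses each tree edge twice, and there are at most $18$ junctions between lists. Hence $\operatorname{alt}_B(X)\le2\operatorname{cr}_F(X)+18$. ∎

## 5. Building the tree

**Lemma 4.** *Let $G$ be connected, with all weights divisible by $4$, and let $r\in V$. A cheap procedure finds, with high probability, a minimum $(v,r)$-cut for every $v\ne r$, stored as in §3.*

*Proof.* Start with $\mu\equiv\infty$. For $\tau=4,8,16,\dots$ up to $W$, run the following phase.

> Let $S=\{v\ne r:\mu(v)\ge\tau\}$, and stop if $S$ is empty. Repeat $O(\log n)$ times: draw an ordering $B$ of $S$ by Lemma 3 and call Search$(G,B,70)$.

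We always have $\mu(v)\ge\lambda(v,r)$. We claim that, at the start of phase $\tau$, equality holds whenever $\lambda(v,r)<\tau$. For $\tau=4$ this is vacuous.

Assume the claim for $\tau$. Then $S=\{v\neq r:\lambda(v,r)\ge\tau\}$. A cut separating two vertices of $S$ separates one of them from $r$, so it has value at least $\tau$. Thus Lemma 3 applies.

Let $\tau\le\lambda(v,r)<2\tau$, and fix a minimum $(v,r)$-cut $X$. Then $\mathbb E[\operatorname{alt}_B(X)]\le70$. By Markov's inequality, $\operatorname{alt}_B(X)\le70$ with probability at least $1/71$. With high probability this happens in some repetition, and then Lemma 1 gives $\mu(v)=\lambda(v,r)$.

A union bound over $v$ proves the claim for $2\tau$. Since $\lambda(v,r)\le W$, all values are correct at the end. ∎

**Proof of the Theorem.** We run procedure (C) in passes. Each pass processes every current bag $U$ with $|U|\ge2$, as follows.

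By (1), the minimum $(v,r)$-cuts of $G_U$ are closed under intersection. Let $M(v,r)$ be the smallest one. Choose $r\in U$ uniformly at random, and write $M_v=M(v,r)$.

Let $n'$ be the number of vertices of $G_U$. Form $H$ from $G_U$ by multiplying all weights by $4n'$ and adding an edge of weight $4$ from $r$ to every other vertex. For $r\notin X$,

$$\delta_H(X)=4\big(n'\delta(X)+|X|\big).$$

As $|X|<n'$, the set $M_v$ is the *unique* minimum $(v,r)$-cut of $H$. So Lemma 4, applied to $H$, finds every $M_v$, together with $\mu(v)=\delta_H(M_v)$ and $|M_v\cap U|$.

Call $v\in U\setminus\{r\}$ *small* if $|M_v\cap U|\le|U|/2$. Scan the small vertices in nonincreasing order of $\mu$. Whenever $v$ lies in no previously selected set, select $M_v$ and write it out. Finally, split $U$ along all selected sets.

We analyse the process assuming that every use of Lemma 4 returns the correct cuts. By a union bound, the actual process agrees with this one with high probability.

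*The splits are valid.* Suppose $M_u$ is selected before $M_v$. Then $v\notin M_u$ and $\mu(v)\le\mu(u)$. Also $u\notin M_v$, since otherwise $M_v$ would be a second minimum $(u,r)$-cut of $H$. Thus $M_u\setminus M_v$ is a $(u,r)$-cut and $M_v\setminus M_u$ is a $(v,r)$-cut. By (2), both are minimum in $H$, and uniqueness gives $M_u\cap M_v=\emptyset$.

The selected sets are therefore disjoint, and writing them out takes $\tilde O(n')$ time. Each remains a minimum cut of $G_U$ when the others are contracted. So splitting along them is a sequence of steps of (C).

*There are $O(\log n)$ passes.* The complement of $M(r,v)$ is a minimum $(v,r)$-cut, so it contains $M(v,r)$. Hence at most one of $M(v,r)$ and $M(r,v)$ contains more than half of $U$. Put $a=|U|-1$. Averaging over $r$, the expected number of vertices of $U\setminus\{r\}$ that are not small is at most $a/2$.

Let the new bags have sizes $a_0+1,a_1+1,\dots$, where the first contains $r$. That bag contains no small vertex, so $\mathbb E[a_0]\le a/2$. Moreover, $a_i\le a/2$ for $i\ge1$, and $\sum_{i\ge0}a_i\le a$. Therefore

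$$\mathbb E\Big[\sum_{i\ge0}a_i^2\Big]\le\mathbb E\Big[a\,a_0+\frac a2(a-a_0)\Big]\le\frac34a^2 .$$

So each pass multiplies the expectation of the integer $\sum_U(|U|-1)^2$ by at most $3/4$. This integer starts below $n^2$, so with high probability it is zero after $O(\log n)$ passes. All bags are then singletons, and by (C) we have a Gomory–Hu tree.

*Each pass is cheap.* Each tree edge contributes two contracted vertices, so the graphs $G_U$ always have fewer than $3n$ vertices in total. The graphs of the new bags arise from $G_U$ exactly as in the size bound. Hence the total number of edges grows by at most $3n$ per pass, and stays $O(m+n\log n)$. Each graph $H$ has fewer than $n'$ additional edges and total weight $O(n(W+1))$. By Lemma 4, each pass is cheap.

The whole algorithm is therefore cheap, and by (A) it runs in $\tilde O(m+n^{1.5})$ time. ∎
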